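\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lam}{\lambda}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\algrule}{\par\noindent\rule[0.5ex]{\columnwidth}{1pt}\par}

\begin{document}

\title{Private proximal bundle methods for solving nonsmooth\\
stochastic convex optimization problems in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that differentially private stochastic convex optimization with nonsmooth Lipschitz losses can be solved to the optimal excess risk with a nearly linear number of subgradient evaluations, in every dimension. For $n$ samples and a constant privacy parameter, the best earlier bound known to us is $\tilde\cO(n^{4/3})$ in the worst dimension. Two methods are analyzed. The first makes a single pass over the data and is optimal up to a factor $\log^{3/2}n$ in the privacy term of the risk. The second is optimal up to a universal constant and uses $\cO(n\log^5 n)$ subgradients. Both use a momentum update resembling the one-cut bundle update of Liang and Monteiro, whose fixed aggregation weight makes the model a linear function of the observed subgradients. Several such models are run together and perturbed by Gaussian noise. The noise levels are chosen so that the trial points are private and a free energy still controls the optimality gap.
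\end{abstract}

\section{Introduction}\label{sec:intro}

Let $X\subset\R^d$ be a compact convex set of diameter at most $D$, let $f(\cdot;z):\R^d\to\R$ be convex and $M$-Lipschitz continuous for every $z$ in a sample space, and consider the problem
\begin{equation}\label{eq:prob}
F_*:=\min\left\{F(x):=\E_{z\sim P}[f(x;z)] : x\in X\right\},
\end{equation}
where $P$ is known only through $n$ independent samples. In differentially private stochastic convex optimization (DP-SCO), an algorithm must return a point $\bar x\in X$ with small excess risk $\E[F(\bar x)]-F_*$ while being $(\varepsilon,\delta)$-differentially private with respect to the samples. In the usual range of $(\varepsilon,\delta)$, the best possible excess risk has order
\begin{equation}\label{eq:optimal}
MD\left(\frac1{\sqrt n}+\frac{\sqrt{d\log(1/\delta)}}{n\varepsilon}\right),
\end{equation}
see \cite{BFTT,BST,SU}. For sufficiently smooth losses, $n$ gradient evaluations suffice to attain \eqref{eq:optimal} \cite{FKT}. Whether a nearly linear number suffices without smoothness has been pursued in a series of papers \cite{ACJJS,AFKT,BFGT,ReSQue,KLL} and, to our knowledge, has remained open. Our goal is to answer this question affirmatively.

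{\it Method outline.}
As in a proximal bundle method, a prox-center $c$ is held fixed while null iterations approximately solve
\begin{equation}\label{eq:prox-intro}
\min_{x\in\R^d}\left\{F(x)+h(x)+\frac1{2\lam}\|x-c\|^2\right\},
\end{equation}
where $h$ is an exact penalty for $X$. A serious update then moves $c$. This arrangement follows Liang and Monteiro \cite{LM}, who show that null iterations need only one aggregated cut, updated with a fixed weight $\tau$, and that this is enough to drive the gap of \eqref{eq:prox-intro} geometrically down to a floor of order $\lam(1-\tau)M^2$. Since $\tau$ does not depend on the data, the aggregated slope is a fixed linear filter of the subgradients, and correlated Gaussian noise can hide any one of them. Our null iterations are momentum steps with a similar filter, and three features keep the floor small in the presence of that noise.
\begin{itemize}
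\item[(C1)] {\bf several weights:} one aggregated slope is kept for each of the weights $\tau_i=1-2^{-i}$, $i=1,\ldots,J$, where $J=\cO(\log n)$;
\item[(C2)] {\bf matched noise:} the noise added to each slope is tied to its weight, so that all the slopes have the same temperature;
\item[(C3)] {\bf random steps:} the trial point takes a short step of random length along a combination of the slopes, instead of jumping to the minimizer of a model.
\end{itemize}

{\it Contribution.}
The results are stated for $\rho$-zero-concentrated differential privacy ($\rho$-zCDP). If $\varepsilon\le\log(1/\delta)$, then $\rho$-zCDP with $\rho=\varepsilon^2/(9\log(1/\delta))$ implies $(\varepsilon,\delta)$-differential privacy. Theorem~\ref{thm:single} gives a $\rho$-zCDP method which evaluates at most one subgradient per sample and has excess risk
\begin{equation}\label{eq:bound-single}
\cO\left(MD\left(\frac1{\sqrt n}+\frac{\sqrt d\,\log^{3/2}n}{n\sqrt\rho}\right)\right).
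\end{equation}
Theorem~\ref{thm:multi} gives a $\rho$-zCDP method which evaluates $\cO(n\log^5n)$ subgradients and has excess risk
\begin{equation}\label{eq:bound-multi}
\cO\left(MD\left(\frac1{\sqrt n}+\frac{\sqrt d}{n\sqrt\rho}\right)\right),
\end{equation}
which is \eqref{eq:optimal} for the above $\rho$. Both results hold for all $d$, $\rho$ and $n\ge2$. Each subgradient evaluation comes with one projection onto $X$ and $\cO(d\log n)$ arithmetic operations. Corollary~\ref{cor:erm} gives the corresponding result for private empirical risk minimization.

{\it Related literature.}
The risk \eqref{eq:optimal} was first attained in \cite{BFTT}. For nonsmooth losses, papers \cite{BFGT,FKT} attain it with $\tilde\cO(n^2)$ subgradients. For constant $\varepsilon$ and the worst value of $d$, this count was lowered to $\tilde\cO(n^{3/2})$ in \cite{AFKT} and to $\tilde\cO(n^{11/8})$ in \cite{KLL}. The best bound we know of is due to Carmon et al.\ \cite{ReSQue}, who attain \eqref{eq:optimal} up to logarithmic factors with
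\begin{equation}\label{eq:resque}
\tilde\cO\left(\min\left\{n,\frac{n^2\varepsilon^2}{d}\right\}+\min\left\{\frac{(nd)^{2/3}}{\varepsilon},\,n^{4/3}\varepsilon^{1/3}\right\}\right)
\end{equation}
subgradients. For constant $\varepsilon$, this is nearly linear only when $d=\tilde\cO(\sqrt n)$. Nearly linear bounds are also known for generalized linear losses \cite{BGM}, and paper \cite{ACJJS} derives one for general losses assuming the existence of a certain bounded estimator. Paper \cite{MN} studies lower bounds for methods which privatize each minibatch separately. The methods below carry a hidden state from one iteration to the next and are not of that form.

Compared with \cite{ReSQue}, the present paper: 1) obtains a nearly linear count in all dimensions; 2) removes the logarithmic factors from the risk; and 3) shows that a single pass suffices if one logarithmic factor is tolerated.

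Several of our tools come from earlier work. A stochastic one-cut method without privacy is given in \cite{LGM}. Correlated noise for running sums goes back to \cite{CSS,DNPR} and is used for optimization in \cite{DPFTRL,ZTC}. Its validity on adaptive streams is proved in \cite{Denisov}, and sums of geometric filters are used to generate it in \cite{BLT}. Combining several momentum vectors was proposed in \cite{AggMo}. Feature (C2) is the fluctuation--dissipation relation behind the colored-noise thermostats of molecular dynamics \cite{CBP}, and the exponential step length in (C3) is due to \cite{ZC}. The cross term used in Subsection~\ref{subsec:gap} is customary in hypocoercivity \cite{Villani}, and the outer loop of Section~\ref{sec:multi} is the localization scheme of \cite{FKT}. The main new observation is that a thermostat with dyadic time scales also produces the correlated noise needed to release running sums privately.

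{\it Organization of the paper.}
Subsection~\ref{subsec:notation} fixes the notation. Section~\ref{sec:problem} lists the assumptions and recalls the one-cut scheme. Section~\ref{sec:method} describes the noisy bundle routine and the single-pass method, and Section~\ref{sec:analysis} analyzes them. Section~\ref{sec:multi} develops the multi-pass method. Section~\ref{sec:conclusion} discusses limitations and remaining questions. Appendix~\ref{sec:technical} contains three standard lemmas.

\subsection{Basic definitions and notation}\label{subsec:notation}

The Euclidean inner product and norm are written $\inner\cdot\cdot$ and $\|\cdot\|$, and $\Pi_X$ is the projection onto $X$. The symbol $\cO(\cdot)$ hides only universal constants, while $\tilde\cO(\cdot)$ also hides logarithmic factors. The differential entropy of a random vector $Y$ with density $q$ is $\Ent(Y):=-\int q\log q$. We call $Y$ \emph{regular} if it has a finite second moment and a density with finite entropy.

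For a sequence $v=(v_j)$ of vectors in $\R^d$, we write $\|v\|_1$, $\|v\|_2$ and $\|v\|_\infty$ for the corresponding norms of $(\|v_j\|)$. Matrices with scalar entries act on such sequences by taking linear combinations of their terms.

The R\'enyi divergence of order $p>1$ is $\mathrm R_p(\mu\|\mu'):=(p-1)^{-1}\log\int(d\mu/d\mu')^p\,d\mu'$. An algorithm is \emph{$\rho$-zCDP} if its output laws $\mu,\mu'$ on any two datasets which differ in one entry satisfy $\mathrm R_p(\mu\|\mu')\le p\rho$ for every $p>1$. We use the following facts from \cite{BS}.
\begin{itemize}
\item[(P1)] The bound $\mathrm R_p\le p\rho$ is preserved by post-processing, and by averaging over randomness which is independent of the data.
\item[(P2)] An adaptive composition of algorithms which are $\rho_1$-zCDP, $\rho_2$-zCDP, \ldots\ is $(\sum_r\rho_r)$-zCDP.
\item[(P3)] A $\rho$-zCDP algorithm is $(\rho+2\sqrt{\rho\log(1/\delta)},\delta)$-differentially private for every $\delta\in(0,1)$.
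\end{itemize}
By (P1), an adaptive composition of $\rho$-zCDP algorithms which read fixed disjoint parts of the dataset is again $\rho$-zCDP.

\section{Problem of interest and a review of the one-cut scheme}\label{sec:problem}

Subsection~\ref{subsec:assume} specifies the oracle model and removes the constraint from \eqref{eq:prob}. Subsection~\ref{subsec:onecut} recalls the scheme of \cite{LM} and explains the difficulty in making it private.

\subsection{Main problem and assumptions}\label{subsec:assume}

The following conditions are in force throughout, for known constants $M,D>0$:
\begin{itemize}
\item[(A1)] $X\subset\R^d$ is a nonempty compact convex set of diameter at most $D$, and $\Pi_X$ can be evaluated;
\item[(A2)] $f$ is jointly measurable, each $f(\cdot;z):\R^d\to\R$ is convex, and a jointly measurable oracle returns a subgradient $f'(x;z)$ of $f(\cdot;z)$ at any $x\in\R^d$, with $\|f'(x;z)\|\le M$;
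\item[(A3)] the dataset consists of $n\ge2$ independent samples from $P$, and $f(x;\cdot)$ is $P$-integrable for every $x$.
\end{itemize}

Three comments are in order. First, (A3) is used only to bound the risk, and the privacy guarantees hold for arbitrary datasets. Second, as in \cite{ReSQue}, the oracle may be called outside $X$. Third, define
\[
h(x):=M\|x-\Pi_X(x)\|,\qquad \phi:=F+h,
\]
and let $h'(x):=M(x-\Pi_X(x))/\|x-\Pi_X(x)\|$ for $x\notin X$ and $h'(x):=0$ for $x\in X$. Then $h$ is convex and $h'(x)\in\partial h(x)$. Since $F$ is $M$-Lipschitz continuous,
\begin{equation}\label{eq:penalty}
F(\Pi_X(x))\le\phi(x)\quad\forall x\in\R^d,\qquad \phi=F\ \text{ on }X.
\end{equation}
Hence it suffices to minimize $\phi$ over $\R^d$ and project the result.

\subsection{Review of the one-cut scheme}\label{subsec:onecut}

This subsection is for comparison only and is not used in the proofs. Take $h=0$ and exact subgradients $F'(x)$. The one-cut scheme of \cite{LM} keeps an affine minorant of $F$, whose slope $a_j$ determines the trial point:
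\begin{equation}\label{eq:onecut}
x_j=c-\lam a_j,\qquad a_{j+1}=\tau a_j+(1-\tau)F'(x_j).
\end{equation}
Let $t_j$ be the best function value found minus the optimal value of the prox subproblem for the minorant. Lemma~4.6 of \cite{LM} shows that null iterations satisfy
\begin{equation}\label{eq:LM}
t_{j+1}-\frac{\bar\varepsilon}4\le\tau\left(t_j-\frac{\bar\varepsilon}4\right)
\qquad\text{whenever}\qquad\frac{\tau}{1-\tau}\ge\frac{8\lam M^2}{\bar\varepsilon}.
\end{equation}

The slopes in \eqref{eq:onecut} are discounted running sums. If each iteration uses a new sample, the techniques of \cite{CSS,DNPR} release all of them with an error of norm about $M\beta$, where $\beta=(1-\tau)\sqrt{d/\rho}$. This error displaces $x_j$ by $\lam M\beta$, which can cost $\lam M^2\beta$ when $F$ is nonsmooth. The bound \eqref{eq:bound-multi} calls for a cost of order $\lam M^2\beta^2$. The routine of the next section achieves this quadratic dependence without smoothness.

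\section{The Single-Pass Private Bundle Method}\label{sec:method}

We first describe the routine which performs the null iterations, and then the method built from it.

\subsection{The noisy bundle routine}\label{subsec:NB}

In the noisy bundle (NB) routine below, $\zeta_j$ and $\xi_j^i$ are standard Gaussian vectors in $\R^d$ and $\theta_j$ is an exponential random variable with mean one. They are independent of each other and of the input.

\algrule
NB
\algrule
\noindent{\bf Input:} a prox-center $c\in\R^d$, a starting point $y\in\R^d$, a prox stepsize $\lam>0$, noise levels $\sigma>0$ and $\gamma\ge0$, an integer $J\ge10$, and samples $z_1,\ldots,z_N$, where $N:=72\cdot2^J$.
\begin{itemize}
\item[0.] Set $\eta=4^{-J}\lam$, $w_J=1/2$, and $w_i=1/(2J-2)$ for $1\le i<J$. Set
\[
x_0=y+\eta\sigma\zeta_0,\qquad \tau_i=1-2^{-i},\qquad s_0^i=\frac{\sigma}{\sqrt{w_i}}\,\xi_0^i\qquad(i=1,\ldots,J).
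\]
\item[1.] For $j=1,\ldots,N$, with $\bar s_{j-1}:=\sum_{i=1}^Jw_is_{j-1}^i$, compute
\begin{align}
x_j&=x_{j-1}-\eta\theta_j\bar s_{j-1},\label{eq:x}\\
g_j&=f'(x_j;z_j)+h'(x_j)+\frac{x_j-c}{\lam}+\gamma\zeta_j,\label{eq:g}\\
s_j^i&=\tau_i(s_{j-1}^i+g_j)+\sigma\sqrt{\frac{1-\tau_i^2}{w_i}}\;\xi_j^i\qquad(i=1,\ldots,J).\label{eq:s}
\end{align}
\end{itemize}
{\bf Output:} $y^+=(x_1+\cdots+x_N)/N$.
\algrule

A few remarks about NB follow. First, the rescaled vector $a_j^i:=(1-\tau_i)s_j^i/\tau_i$ equals $\tau_ia_{j-1}^i+(1-\tau_i)g_j$ plus noise. It is thus the slope of a one-cut model as in \eqref{eq:onecut}, with the penalty and the prox term linearized too. Second, the number of iterations is fixed in advance, as in \cite{LGM}, so no function values are needed. Third, only the combinations $\bar s_j$ influence the trial points, and the individual vectors $s_j^i$ are never released. Finally, $\gamma$ is zero until Section~\ref{sec:multi}.

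To state the accuracy of NB, let $Q$ be either $P$ or the uniform distribution on a finite list of samples, and define
\begin{equation}\label{eq:psi}
\psi(x):=\E_{z\sim Q}[f(x;z)]+h(x)+\frac{\|x-c\|^2}{2\lam},\qquad
\hat x:=\mathop{\rm argmin}\psi,\qquad U:=\psi-\psi(\hat x).
\end{equation}
We call $U$ the \emph{prox gap}. The following result is the counterpart of \eqref{eq:LM}.

\begin{proposition}\label{prop:gap}
If $z_1,\ldots,z_N$ are independent samples from $Q$, then
\begin{equation}\label{eq:gap}
\E[U(y^+)]\le\frac14U(y)+\lam\left(\frac{18(32M^2+d\gamma^2)}{2^J}+\frac{56Jd\sigma^2}{4^J}\right).
\end{equation}
\end{proposition}

The privacy of NB is expressed through the quantity
\begin{equation}\label{eq:chi}
\chi(v):=\|v\|_1\max_{1\le j\le N}\|v_1+\cdots+v_j\|,\qquad v=(v_1,\ldots,v_N)\in(\R^d)^N.
\end{equation}

\begin{proposition}\label{prop:privacy}
Let $\cI\subset\{1,\ldots,N\}$ and $\rho>0$. Assume that every $v\in(\R^d)^N$ which vanishes outside $\cI$ and satisfies $\|v\|_\infty\le2M$ can be written as $v=\gamma v'+v''$ with
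\begin{equation}\label{eq:split}
\|v'\|_2^2+\frac{3J^2\chi(v'')}{\sigma^2}\le2\rho.
\end{equation}
Let $\mu$ and $\mu'$ be the laws of $(x_0,\ldots,x_N)$ for two fixed sample sequences which agree outside $\cI$, the other inputs being the same. Then $\mathrm R_p(\mu\|\mu')\le p\rho$ for every $p>1$.
\end{proposition}

\subsection{The method and its complexity}\label{subsec:SPB}

The single-pass bundle (SPB) method calls NB on batches of doubling size and makes a serious update after each call. Let
\begin{equation}\label{eq:beta}
\beta_J:=2^{-J/2}+2^{-J}J^{3/2}\sqrt{d/\rho}.
\end{equation}

\algrule
SPB
\algrule
\begin{itemize}
\item[0.] Given $\rho>0$, choose $c_9\in X$ independently of the data and set $\bar J=\lfloor\log_2(n/144)\rfloor$.
\item[1.] For $J=10,\ldots,\bar J$, let $y^+$ be the output of NB on the next $72\cdot2^J$ unread samples, with
\[
c=y=c_{J-1},\qquad\lam=\frac{D}{40M\beta_J},\qquad\sigma^2=\frac{6J^2M^2}{\rho},\qquad\gamma=0,
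\]
and make the {\bf serious update} $c_J=\Pi_X(y^+)$.
\item[2.] Return the last prox-center.
\end{itemize}
\algrule

The dataset is large enough for these batches, since their total size is less than $144\cdot2^{\bar J}\le n$. Our first main result is as follows.

\begin{theorem}\label{thm:single}
Under (A1)--(A3), SPB is $\rho$-zCDP, calls the subgradient oracle at most once per sample, and has excess risk bounded by \eqref{eq:bound-single}.
\end{theorem}

If $d\log^3n\le\rho n$, the risk of SPB is $\cO(MD/\sqrt n)$. This accuracy requires on the order of $n$ oracle calls even without privacy \cite{NY}, so in that range both the risk and the number of calls are optimal up to constants.

\section{Analysis of SPB}\label{sec:analysis}

Subsections~\ref{subsec:gap} and~\ref{subsec:privacy} prove Propositions~\ref{prop:gap} and~\ref{prop:privacy}, respectively. Subsection~\ref{subsec:total} derives Theorem~\ref{thm:single} from them.

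\subsection{Bounding the prox gap}\label{subsec:gap}

In this subsection the $z_j$ are independent samples from $Q$, and we abbreviate
\begin{equation}\label{eq:abbrev}
\omega:=2^{-J},\qquad\Theta:=\eta\sigma^2,\qquad A:=Jd\Theta,\qquad G^2:=32M^2+d\gamma^2.
\end{equation}
Thus $\tau_J=1-\omega$, $\eta=\lam\omega^2$ and $N\omega=72$. The vector
\[
\psi'(x):=\E_{z\sim Q}[f'(x;z)]+h'(x)+(x-c)/\lam
\]
is a subgradient of $\psi$ at $x$. Moreover, $\psi'(x_j)$ is the conditional mean of $g_j$ given $\theta_j$ and everything generated before iteration $j$.

\begin{lemma}\label{lem:basic}
For every $x\in\R^d$ and $1\le j\le N$:
\begin{itemize}
\item[a)] $U(x)\ge\|x-\hat x\|^2/(2\lam)$ and $\inner{\psi'(x)}{x-\hat x}\ge U(x)+\|x-\hat x\|^2/(2\lam)$;
\item[b)] $\|\hat x-c\|\le2\lam M$ and $U(c)\le2\lam M^2$;
\item[c)] all iterates have finite second moments, and $\E\|g_j\|^2\le G^2+4\E[U(x_j)]/\lam$.
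\end{itemize}
\end{lemma}

\begin{proof}
a) Both inequalities hold because $\psi$ is $(1/\lam)$-strongly convex.

b) The function $\psi-\|\cdot-c\|^2/(2\lam)$ is convex and $2M$-Lipschitz continuous, and $(c-\hat x)/\lam$ is one of its subgradients at $\hat x$. This gives the first bound. It also gives $U(c)\le2M\|c-\hat x\|-\|c-\hat x\|^2/(2\lam)\le2\lam M^2$.

c) By \eqref{eq:g} and b), we have $\|g_j-\gamma\zeta_j\|\le4M+\|x_j-\hat x\|/\lam$. Finiteness of the second moments follows by induction. Squaring, and using a) and the independence of $\zeta_j$, yields the inequality.
\end{proof}

For $S=(s^1,\ldots,s^J)$, let $\|S\|_w^2:=\sum_iw_i\|s^i\|^2$ and define the \emph{energy}
\[
H(x,S):=U(x)+\frac\eta2\|S\|_w^2.
\]
We follow the state of NB at two moments of each iteration. Put
\[
S_j:=(s_j^i)_{i=1}^J,\qquad\tilde s_j^i:=s_{j-1}^i+g_j,\qquad\tilde S_j:=(\tilde s_j^i)_{i=1}^J,\qquad
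Y_j:=(x_j,S_j),\qquad\tilde Y_j:=(x_j,\tilde S_j),
\]
and
\[
K_j:=\eta\,\E\|\tilde S_j\|_w^2,\qquad E_j:=\E[H(\tilde Y_j)]=\E[U(x_j)]+K_j/2.
\]
The noise in \eqref{eq:s} adds an energy of order $d\Theta$ at every iteration, whereas \eqref{eq:gap} allows a total of order $A$ over all $N$ iterations. For this reason we work with the \emph{free energy}
\[
\Phi(Y):=\E[H(Y)]-\Theta\,[\Ent(Y)-\Ent(Y_0)],
\]
defined for regular random vectors $Y$ in $\R^{d(J+1)}$. The next result compares it with the energy.

\begin{lemma}\label{lem:compare}
The free energy has the following properties:
\begin{itemize}
\item[a)] $\Phi(Y_0)\le U(y)+\eta M^2+A$;
\item[b)] $\Phi(Y)\ge\E[H(Y)]/2-A$ for every regular $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
a) We have $\eta\E\|S_0\|_w^2=A$. Since $\psi-\|\cdot-c\|^2/(2\lam)$ is $2M$-Lipschitz continuous and $\eta\le\lam$,
\[
\E[U(x_0)]\le U(y)+2M\eta\sigma\sqrt d+\frac{\eta^2\sigma^2d}{2\lam}\le U(y)+\eta M^2+\frac32d\Theta.
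\]
The claim follows because $3d\Theta\le A$.

b) Lemma~\ref{lem:entropy}(b) with $V=H/(2\Theta)$, together with Lemma~\ref{lem:basic}(a), gives
\[
\Ent(Y)\le\frac{\E[H(Y)]}{2\Theta}+\log\int e^{-H/(2\Theta)}
\le\frac{\E[H(Y)]}{2\Theta}+\frac d2\log(4\pi\lam\Theta)+\frac d2\sum_{i=1}^J\log\frac{4\pi\sigma^2}{w_i}.
\]
The Gaussian vector $Y_0$ has entropy
\[
\Ent(Y_0)=\frac d2\log(2\pi e\,\eta\Theta)+\frac d2\sum_{i=1}^J\log\frac{2\pi e\,\sigma^2}{w_i}.
\]
Since $2\le e$ and $(d/2)\log(\lam/\eta)=Jd\log2\le Jd$, subtracting gives $\Ent(Y)-\Ent(Y_0)\le\E[H(Y)]/(2\Theta)+Jd$. This is b).
\end{proof}

The following lemma is the central step. Its first part uses (C3). Its second part uses (C2) to charge the noise only at the slowest rate $\omega$.

\begin{lemma}\label{lem:free}
For every $1\le j\le N$, the vectors $\tilde Y_j$ and $Y_j$ are regular, and:
\begin{itemize}
\item[a)] $\Phi(\tilde Y_j)\le\Phi(Y_{j-1})+\eta\,\E\|g_j\|^2/2$;
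\item[b)] $\Phi(Y_j)\le\Phi(\tilde Y_j)-\omega K_j/2+3\omega A$.
\end{itemize}
\end{lemma}

\begin{proof}
The vector $Y_0$ is regular, so we may assume by induction that $Y_{j-1}$ is regular.

a) Lemma~\ref{lem:exp}, applied conditionally on $Y_{j-1}$ with $v=-\eta\bar s_{j-1}$, gives
\[
\E[U(x_j)]-\E[U(x_{j-1})]=-\eta\,\E\inner{\psi'(x_j)}{\bar s_{j-1}}=-\eta\,\E\inner{g_j}{\bar s_{j-1}}.
\]
Since $\sum_iw_i=1$, we also have
\[
\frac\eta2\|\tilde S_j\|_w^2=\frac\eta2\|S_{j-1}\|_w^2+\eta\inner{g_j}{\bar s_{j-1}}+\frac\eta2\|g_j\|^2.
\]
The inner products cancel, so that $\E[H(\tilde Y_j)]=\E[H(Y_{j-1})]+\eta\E\|g_j\|^2/2$.

The triple $(\theta_j,z_j,\zeta_j)$ is independent of $Y_{j-1}$. For a fixed value of it, the map $Y_{j-1}\mapsto\tilde Y_j$ first translates $x$ by a function of $S$, and then translates $S$ by a measurable function of $x$. Both maps are bijections, and both preserve Lebesgue measure by Fubini's theorem. By Lemma~\ref{lem:entropy}(a), $\tilde Y_j$ is regular and $\Ent(\tilde Y_j)\ge\Ent(Y_{j-1})$. This proves a).

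b) Let $\tau:=\tau_J$ and $r_i:=\tau_i/\tau\in(0,1]$. Let $(u^i)_i$ and $(\tilde u^i)_i$ be two copies of $S_0$, independent of each other and of $\tilde Y_j$. Define $S'$ and $S''$ by
\[
(s')^i=\tau\tilde s_j^i+\sqrt{1-\tau^2}\,u^i,\qquad(s'')^i=r_i(s')^i+\sqrt{1-r_i^2}\,\tilde u^i.
\]
Since $r_i\tau=\tau_i$ and $r_i^2(1-\tau^2)+1-r_i^2=1-\tau_i^2$, relation \eqref{eq:s} shows that $(x_j,S'')$ has the law of $Y_j$.

The passage from $\tilde Y_j$ to $(x_j,S')$ changes the mean energy by $(1-\tau^2)(A-K_j)/2$. By Lemma~\ref{lem:entropy}(a), it preserves regularity and lowers the entropy by at most $Jd\log(1/\tau)$. Using $\omega\le1-\tau^2\le2\omega$ and $\log(1/\tau)\le2\omega$, we obtain
\[
\Phi(x_j,S')\le\Phi(\tilde Y_j)-\omega K_j/2+3\omega A.
\]
Now consider the probability measure with density proportional to $e^{-H/\Theta}$. Under it, $x$ and $S$ are independent and $S$ has the law of $S_0$. It is therefore invariant under the passage from $(x_j,S')$ to $(x_j,S'')$. Lemma~\ref{lem:entropy}(c) with $V=H/\Theta$ then shows that $Y_j$ is regular and $\Phi(Y_j)\le\Phi(x_j,S')$.
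\end{proof}

Summing these inequalities bounds both the energy and the accumulated size of the slopes.

\begin{lemma}\label{lem:energy}
Let $B:=U(y)+N\eta G^2+218A$. Then $\max_{1\le j\le N}E_j\le4B$ and $\sum_{j=1}^{N-1}K_j\le4B/\omega$.
\end{lemma}

\begin{proof}
Let $\bar E:=\max_jE_j$, which is finite. Lemma~\ref{lem:basic}(c) implies that $\eta\E\|g_l\|^2/2\le\eta G^2/2+2\omega^2\bar E$ for every $l$. Hence Lemmas~\ref{lem:compare} and~\ref{lem:free} give, for every $1\le j\le N$,
\[
\frac{E_j}2+\frac\omega2\sum_{l=1}^{j-1}K_l
\le U(y)+\eta M^2+(2+3N\omega)A+\frac{N\eta G^2}2+2N\omega^2\bar E
\le B+\frac{\bar E}4.
\]
The last inequality uses $N\omega=72$, $M^2\le NG^2/2$ and $144\,\omega\le144/1024<1/4$. Choosing $j$ with $E_j=\bar E$ yields $\bar E\le4B$. Choosing $j=N$ then yields the second bound.
\end{proof}

It remains to show that small slopes force a small average gap.

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
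Set $W_0=K_0=0$, and for $j\ge1$ define
\[
W_j:=\E\inner{x_j-\hat x}{\tilde s_j^J},\qquad V_j:=\frac{\E\|x_j-\hat x\|^2}{2\lam}.
\]
By step 0 of NB and \eqref{eq:s}, we have $\E\inner{x_j-\hat x}{s_j^J}=(1-\omega)W_j$ for every $j\ge0$. Together with \eqref{eq:x} and $\E[\theta_j]=1$, this gives
\begin{equation}\label{eq:virial}
\E\inner{x_j-\hat x}{g_j}=W_j-(1-\omega)W_{j-1}+\eta\,\E\inner{\bar s_{j-1}}{s_{j-1}^J}.
\end{equation}
By Lemma~\ref{lem:basic}(a), the left side is at least $\E[U(x_j)]+V_j$.

We next bound the terms on the right. Convexity and $w_J=1/2$ give $\|\bar s_j\|\le\|S_j\|_w$ and $\|s_j^J\|\le\sqrt2\|S_j\|_w$. Step 0 of NB and \eqref{eq:s} give $\eta\E\|S_j\|_w^2\le K_j+A$. Therefore
\begin{equation}\label{eq:cross1}
\eta\,\E\inner{\bar s_j}{s_j^J}\le\sqrt2\,(K_j+A)\qquad\forall j\ge0.
\end{equation}
Young's inequality and $\lam\omega^2=\eta$ give
\begin{equation}\label{eq:cross2}
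\omega W_j\le V_j+\frac\eta2\,\E\|\tilde s_j^J\|^2\le V_j+K_j\le2E_j\qquad\forall j\ge1.
\end{equation}
Summing \eqref{eq:virial} over $j=1,\ldots,N$, and using \eqref{eq:cross1}, \eqref{eq:cross2} and Lemma~\ref{lem:energy}, we find
\begin{align*}
\sum_{j=1}^N\E[U(x_j)]
&\le W_N+\sum_{j=1}^{N-1}(\omega W_j-V_j)+\sqrt2\sum_{j=1}^{N-1}K_j+\sqrt2\,NA\\
&\le\frac{8B}\omega+(1+\sqrt2)\frac{4B}\omega+\sqrt2\,NA\le\frac{18B}\omega+\sqrt2\,NA.
\end{align*}
Dividing by $N=72/\omega$ and using the convexity of $U$, we conclude that
\[
\E[U(y^+)]\le\frac B4+\sqrt2A\le\frac{U(y)}4+18\lam\omega G^2+56A.
\]
By \eqref{eq:abbrev}, this is \eqref{eq:gap}.
\end{proof}

\subsection{Bounding the privacy loss}\label{subsec:privacy}

Let $Z$ be the shift $Z(v_1,\ldots,v_N):=(0,v_1,\ldots,v_{N-1})$, let $\tau_0:=0$, and define
\[
T_i:=(\Id-\tau_iZ)^{-1}\quad(i=0,\ldots,J),\qquad
\bar T:=\sum_{i=1}^Jw_i\tau_iT_i,\qquad\sigma_i:=\sigma\sqrt{w_i(1-\tau_i^2)}\quad(i\ge1).
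\]
Thus $(T_iv)_j=\sum_{l=1}^j\tau_i^{j-l}v_l$, which we read as zero for $j=0$. Write $\hat g_j:=g_j-\gamma\zeta_j$, and let $\hat g$, $\zeta$ and $\xi^i$ denote the sequences indexed by $j=1,\ldots,N$. Unrolling \eqref{eq:s} gives
\begin{equation}\label{eq:unroll}
\bar s_j=(\bar T\hat g)_j+\left[\gamma(\bar T\zeta)_j+\sum_{i=1}^J\sigma_i(T_i\xi^i)_j+\sigma\sum_{i=1}^J\sqrt{w_i}\,\tau_i^j\xi_0^i\right],\qquad j=0,\ldots,N.
\end{equation}
The next lemma shows that a change of $\hat g$ can be reproduced by a small change of the $\xi^i$.

\begin{lemma}\label{lem:filter}
For every $v\in(\R^d)^N$:
\begin{itemize}
\item[a)] $\|T_iv\|_2^2\le2^{i+1}\chi(v)$ for $i=0,\ldots,J$;
\item[b)] there are $u^1,\ldots,u^J\in(\R^d)^N$ with $\bar Tv=\sum_i\sigma_iT_iu^i$ and $\sum_i\|u^i\|_2^2\le3J^2\chi(v)/\sigma^2$.
\end{itemize}
\end{lemma}

\begin{proof}
a) The entries of $T_i$ are nonnegative, and its row and column sums are at most $2^i$. Hence $\|T_iv\|_1\le2^i\|v\|_1$. Let $q$ be the sequence of partial sums of $v$. Then $v=(\Id-Z)q$ and $T_iv=q-2^{-i}T_iZq$, so that $\|T_iv\|_\infty\le2\|q\|_\infty$. The claim follows from $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$.

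b) Let $\kappa_i:=\sum_{l=i}^Jw_l\tau_l\in[0,1]$. Since $\tau_i-\tau_{i-1}=2^{-i}$, we have $T_i-T_{i-1}=2^{-i}T_iZT_{i-1}$. Summation by parts then gives
\[
\bar T=\kappa_1T_1+\sum_{i=2}^J\kappa_i(T_i-T_{i-1})=\kappa_1T_1+\sum_{i=2}^J\kappa_i2^{-i}T_iZT_{i-1}.
\]
So the required identity holds with $u^1:=\kappa_1v/\sigma_1$ and $u^i:=\kappa_i2^{-i}ZT_{i-1}v/\sigma_i$ for $i\ge2$. Using $w_i\ge1/(2J)$, $1-\tau_1^2=3/4$, $1-\tau_i^2\ge2^{-i}$ and a), we get
\[
\|u^1\|_2^2\le\frac{8J}{3\sigma^2}\|v\|_2^2\le\frac{16J\chi(v)}{3\sigma^2},\qquad
\|u^i\|_2^2\le\frac{2J}{\sigma^2}\,2^{-i}\|T_{i-1}v\|_2^2\le\frac{2J\chi(v)}{\sigma^2}\quad(i\ge2).
\]
Finally, $16/3+2(J-1)\le3J$.
\end{proof}

The subgradients depend on the earlier noise through the trial points. As in \cite{Denisov}, a triangular change of variables takes care of this dependence.

\begin{proof}[Proof of Proposition~\ref{prop:privacy}]
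By (P1), we may fix $\zeta_0$ and $\theta_1,\ldots,\theta_N$. Then $x_j$ is a function of $\bar s_0,\ldots,\bar s_{j-1}$ which does not involve the samples. It therefore suffices to compare the two laws of $\bar s:=(\bar s_0,\ldots,\bar s_N)$.

Write \eqref{eq:unroll} as $\bar s=\bar T\hat g+\Lambda\Xi$. Here $\bar T$ is given a zero row of index $0$, the sequence $\Xi$ lists the Gaussian vectors in the bracket, and $\Lambda$ is a deterministic matrix. This matrix has full row rank, because $\xi_j^1$ occurs in row $j$ and in no earlier row. Let $\Lambda\Lambda^\top=LL^\top$ with $L$ lower triangular and invertible. The rows of $L^{-1}\Lambda$ are orthonormal, so $\hat\xi:=L^{-1}\Lambda\Xi$ consists of independent standard Gaussian vectors $\hat\xi_0,\ldots,\hat\xi_N$. Put
\[
o:=L^{-1}\bar s=L^{-1}\bar T\hat g+\hat\xi .
\]
The term $(L^{-1}\bar T\hat g)_j$ involves only $\hat g_1,\ldots,\hat g_j$. These depend only on the samples and on $\bar s_0,\ldots,\bar s_{j-1}$, and hence on $o_0,\ldots,o_{j-1}$. Denote this term by $m_j(o)$ for the first sample sequence and by $m_j'(o)$ for the second. With $\varphi$ the standard Gaussian density on $\R^d$, the two densities of $o$ are then
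\[
q(o)=\prod_{j=0}^N\varphi(o_j-m_j(o)),\qquad q'(o)=\prod_{j=0}^N\varphi(o_j-m'_j(o)).
\]

A given value of $o$ determines the same trial points for both sample sequences. Hence $m(o)-m'(o)=L^{-1}\bar Tv$, where $v$ vanishes outside $\cI$ and $\|v\|_\infty\le2M$. Split $v=\gamma v'+v''$ as in \eqref{eq:split}, and let $u^i$ be given by Lemma~\ref{lem:filter}(b) for $v''$. Let $\Xi^*$ be the value of $\Xi$ with $\zeta=v'$, $\xi^i=u^i$ and $\xi_0^i=0$. Then $\bar Tv=\Lambda\Xi^*$, and so
\begin{equation}\label{eq:sens}
\|m(o)-m'(o)\|_2^2=\|L^{-1}\Lambda\Xi^*\|_2^2\le\|\Xi^*\|_2^2\le2\rho\qquad\text{for every }o.
\end{equation}
Completing the square gives
\[
q(o)^pq'(o)^{1-p}=\exp\left(\frac{p(p-1)}2\|m(o)-m'(o)\|_2^2\right)\prod_{j=0}^N\varphi\big(o_j-p\,m_j(o)-(1-p)m_j'(o)\big).
\]
The last product has integral one, as is seen by integrating over $o_N,o_{N-1},\ldots,o_0$ in turn. By \eqref{eq:sens}, $\int q^p(q')^{1-p}\le e^{p(p-1)\rho}$, which is the desired bound.
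\end{proof}

\subsection{The excess risk of SPB}\label{subsec:total}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
The claim on the oracle calls is clear. Each sample occupies at most one position of one call to NB. If $v$ has a single nonzero term, of norm at most $2M$, then $\chi(v)\le4M^2$. Hence \eqref{eq:split} holds with $v'=0$, $v''=v$ and $\sigma^2=6J^2M^2/\rho$. By Proposition~\ref{prop:privacy}, each call is $\rho$-zCDP. The calls read disjoint batches, so SPB is $\rho$-zCDP.

Let $\Delta_J:=\E[F(c_J)]-F_*$. Fix $10\le J\le\bar J$, condition on $c=c_{J-1}\in X$, and take $Q=P$ in \eqref{eq:psi}. By \eqref{eq:penalty},
\[
F(c_J)\le\psi(y^+),\qquad\psi(c)=F(c),\qquad\psi(\hat x)\le F_*+\frac{D^2}{2\lam}.
\]
The last term of \eqref{eq:gap} equals $\lam M^2(576\cdot2^{-J}+336\cdot4^{-J}J^3d/\rho)$, which is at most $576\lam M^2\beta_J^2$. Proposition~\ref{prop:gap} and the choice of $\lam$ therefore give
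\[
\Delta_J\le\frac{\Delta_{J-1}}4+\frac{3D^2}{8\lam}+576\lam M^2\beta_J^2\le\frac{\Delta_{J-1}}4+30MD\beta_J.
\]
We have $\Delta_9\le MD\le60MD\beta_9$ and $\beta_{J-1}\le2\beta_J$. By induction, $\Delta_J\le60MD\beta_J$. If $\bar J\ge10$, then \eqref{eq:bound-single} follows from \eqref{eq:beta}, $2^{\bar J}>n/288$ and $\bar J\le\log_2n$. Otherwise $n<144\cdot2^{10}$, and \eqref{eq:bound-single} follows from $\Delta_9\le MD$.
\end{proof}

\section{A Multi-Pass Method with Optimal Excess Risk}\label{sec:multi}

This section removes the logarithm from \eqref{eq:bound-single} by using each sample a polylogarithmic number of times. The influence of one sample then has two parts. Its slowly varying part is hidden by the independent noise $\gamma\zeta_j$ at no logarithmic cost. The rest is small enough to be hidden by the $\xi_j^i$ at a low temperature.

The routine below performs a whole cycle of null iterations at one prox-center, for the empirical distribution of a batch.

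\algrule
CYCLE
\algrule
\noindent{\bf Input:} a prox-center $c\in\R^d$, scalars $\lam,\rho>0$, a batch $\cB$ of $b$ samples, and an integer $J\ge10$ with $2^J\ge bJ^4$.
\begin{itemize}
\item[0.] Let $R$ be the power of two in $[J^3,2J^3)$. Set $N=72\cdot2^J$, $m=N/R$ and $y_0=c$. Divide $\{1,\ldots,N\}$ into $R$ consecutive blocks of length $m$.
\item[1.] For $r=1,\ldots,J$, draw $N$ indices independently and uniformly from $\{1,\ldots,b\}$. If some index occurs more than $2m/b$ times within one block, set $y_r=y_{r-1}$. Otherwise, let $y_r$ be the output of NB on the $N$ indexed samples, with the given $(c,\lam,J)$ and
\[
y=y_{r-1},\qquad\gamma^2=\frac{16M^2N}{\rho_rb^2},\qquad\sigma^2=\frac{96M^2N^2}{J\rho_rb^2},\qquad\text{where }\rho_r:=2^{r-J-1}\rho.
\]
\end{itemize}
{\bf Output:} $y_J$.
\algrule

Note that $bR<2bJ^3\le2^J$. In particular, $R$ divides $2^J$ and $m$ is an integer.

\begin{proposition}\label{prop:cycle}
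CYCLE calls the subgradient oracle at most $72J2^J$ times, and:
\begin{itemize}
\item[a)] it is $\rho$-zCDP with respect to $\cB$;
\item[b)] if $U$ is the prox gap \eqref{eq:psi} for the uniform distribution on $\cB$, then
\[
\E[U(y_J)]=\cO\left(\lam M^2\left(2^{-J}+\frac d{\rho b^2}\right)\right).
\]
\end{itemize}
\end{proposition}

\begin{proof}
The count of oracle calls is immediate.

a) Since $\sum_r\rho_r\le\rho$, it suffices by (P2) to show that round $r$ is $\rho_r$-zCDP for each fixed $y_{r-1}$. The indices are independent of the data, so by (P1) we may fix them. If they fail the test in step 1, no sample is read. Otherwise, let $\cI$ be the set of positions at which the changed sample is used. Each block contains at most $q:=2m/b$ of them.

Let $v$ vanish outside $\cI$ and satisfy $\|v\|_\infty\le2M$. Define $v'$ by letting $\gamma v'_j$ be the average of $v$ over the block containing $j$, and put $v'':=v-\gamma v'$. Then $\|\gamma v'\|_\infty\le2Mq/m=4M/b$, and hence $\|v'\|_2^2\le\rho_r$.

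On each block, the terms of $v''$ sum to zero and their norms sum to at most $4Mq$. Thus $\|v''\|_1\le4MqR$, and every partial sum of $v''$ has norm at most $2Mq$. It follows that
\[
\chi(v'')\le8M^2q^2R=\frac{32M^2N^2}{Rb^2}\le\frac{32M^2N^2}{J^3b^2},
\qquad\text{and so}\qquad\frac{3J^2\chi(v'')}{\sigma^2}\le\rho_r.
\]
Proposition~\ref{prop:privacy} now applies with $\rho_r$ in place of $\rho$.

b) The number of occurrences of an index in a block is binomial with mean $m/b\ge36J$. By the Chernoff bound, it exceeds twice its mean with probability at most $e^{-m/(3b)}\le e^{-12J}$. Hence the test fails with probability at most $bRe^{-12J}\le2^Je^{-12J}\le1/12$.

Let $y^+$ be the point NB would return if it were run whatever the result of the test. Since $U\ge0$, we have $U(y_r)\le U(y^+)+U(y_{r-1})\mathbf 1\{\text{the test fails}\}$. Proposition~\ref{prop:gap} applies to $y^+$ conditionally on $y_{r-1}$. Substituting $\gamma$, $\sigma$ and $N=72\cdot2^J$ into \eqref{eq:gap}, we obtain
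\[
\E[U(y_r)]\le\frac13\,\E[U(y_{r-1})]+C\lam M^2\left(2^{-J}+\frac{2^{J-r+1}d}{\rho b^2}\right)
\]
for a universal constant $C$. Statement b) follows by unrolling this recursion, because $\sum_{r\le J}(2/3)^{J-r}\le3$ and $U(y_0)\le2\lam M^2$ by Lemma~\ref{lem:basic}(b).
\end{proof}

The multi-pass bundle (MPB) method runs CYCLE on disjoint batches with decreasing prox stepsizes. Let
\[
\alpha:=\frac1{\sqrt n}+\frac{\sqrt d}{n\sqrt\rho}.
\]

\algrule
MPB
\algrule
\begin{itemize}
\item[0.] Given $\rho>0$, choose $c_0\in X$ independently of the data and set $\bar k=\lfloor\log_2n\rfloor$.
\item[1.] For $k=1,\ldots,\bar k$, let $\cB_k$ consist of the next $b_k:=\lfloor2^{-k}n\rfloor$ unread samples, let $J_k$ be the least integer $J\ge10$ with $2^J\ge b_kJ^4$, and set $\lam_k=8^{-k}D/(M\alpha)$. Make the {\bf serious update}
\[
c_k=\mathrm{CYCLE}(c_{k-1},\lam_k,\rho,\cB_k,J_k).
\]
\item[2.] Return $\Pi_X(c_{\bar k})$.
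\end{itemize}
\algrule

\begin{theorem}\label{thm:multi}
Under (A1)--(A3), MPB is $\rho$-zCDP, calls the subgradient oracle $\cO(n\log^5n)$ times, and has excess risk $\cO(MD\alpha)$. In particular, if $0<\varepsilon\le\log(1/\delta)$ and $\rho=\varepsilon^2/(9\log(1/\delta))$, then MPB is $(\varepsilon,\delta)$-differentially private and its excess risk is at most a universal constant times \eqref{eq:optimal}.
\end{theorem}

\begin{proof}
The batches are disjoint, so privacy follows from Proposition~\ref{prop:cycle}(a). We have $J_k>10$, since $2^{10}<10^4$. The minimality of $J_k$ then gives $2^{J_k}<2b_kJ_k^4$, and hence $J_k=\cO(\log n)$. The number of oracle calls is thus at most $144\sum_kb_kJ_k^5=\cO(n\log^5n)$.

Let $\hat x_k$ and $U_k$ be the minimizer and the prox gap in \eqref{eq:psi} for the $k$-th cycle, and let $\hat x_0$ be a solution of \eqref{eq:prob}. Since $2^{J_k}\ge b_k\ge2^{-k-1}n$, Proposition~\ref{prop:cycle}(b) gives
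\begin{equation}\label{eq:ek}
e_k:=\E[U_k(c_k)]=\cO(\lam_kM^24^k\alpha^2)=\cO(2^{-k}MD\alpha).
\end{equation}
By Lemma~\ref{lem:basic}(a), $\E\|c_k-\hat x_k\|^2\le2\lam_ke_k$. The pair $(c_{k-1},\hat x_{k-1})$ is independent of $\cB_k$. Hence Lemma~\ref{lem:stability}, applied conditionally with $u=\hat x_{k-1}$, yields
\[
\E[\phi(\hat x_k)]-\E[\phi(\hat x_{k-1})]\le\frac{\E\|\hat x_{k-1}-c_{k-1}\|^2}{2\lam_k}+\frac{2\lam_kM^2}{b_k}.
\]
The first term on the right is at most $D^2/(2\lam_1)$ if $k=1$, and at most $8e_{k-1}$ if $k\ge2$. Summing over $k$, and using \eqref{eq:penalty} and the $2M$-Lipschitz continuity of $\phi$, we get
\[
\E[F(\Pi_X(c_{\bar k}))]-F_*\le\frac{D^2}{2\lam_1}+8\sum_{k=1}^{\bar k-1}e_k+\sum_{k=1}^{\bar k}\frac{2\lam_kM^2}{b_k}+2M\sqrt{2\lam_{\bar k}e_{\bar k}}.
\]
The first three terms are $\cO(MD\alpha)$, by \eqref{eq:ek} and $1/n\le\alpha^2$. The last one is $\cO(4^{-\bar k}MD)$, and $4^{-\bar k}\le4/n^2\le4\alpha$. This proves the risk bound. The final statement follows from (P3), since $\rho+2\sqrt{\rho\log(1/\delta)}\le\varepsilon/9+2\varepsilon/3$.
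\end{proof}

A single cycle solves the empirical problem, for which the term $1/\sqrt n$ is absent from the optimal risk \cite{BST}.

\begin{corollary}\label{cor:erm}
Assume (A1) and (A2), and let $\hat F$ be the average loss over an arbitrary dataset of size $n$. Suppose that $\hat\alpha:=\sqrt d/(n\sqrt\rho)\le1$, and put $\ell:=\log(2n/\hat\alpha)$. Then there is a $\rho$-zCDP algorithm which makes $\cO(n\ell^5+\ell/\hat\alpha^2)$ oracle calls and returns $\bar x\in X$ with $\E[\hat F(\bar x)]-\min_X\hat F=\cO(MD\hat\alpha)$.
\end{corollary}

\begin{proof}
Run CYCLE on the whole dataset with a fixed $c\in X$, with $\lam=D/(M\hat\alpha)$, and with the least $J\ge10$ such that $2^J\ge\max\{nJ^4,\hat\alpha^{-2}\}$. Return $\bar x=\Pi_X(y_J)$. By minimality, $2^J<2\max\{nJ^4,\hat\alpha^{-2}\}$ and $J=\cO(\ell)$, which gives the number of calls. Applying \eqref{eq:penalty} to $\hat F$, we have $\hat F(\bar x)\le\psi(y_J)\le\min_X\hat F+D^2/(2\lam)+U(y_J)$. Proposition~\ref{prop:cycle} completes the proof.
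\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that nonsmooth DP-SCO can be solved to the optimal excess risk with $\cO(n\log^5n)$ subgradients, and to within a factor $\log^{3/2}n$ of it in a single pass. The fixed weights of the momentum update serve two purposes in the proof. They make the released vectors linear in the subgradients, which gives privacy. They also make each noisy aggregation step preserve a Gaussian law, which gives accuracy.

The results are stated in a model with exact arithmetic and exact sampling of Gaussian and exponential variables. The constants have not been optimized and are too large for practical use.

Some questions remain open. First, we do not know whether a single pass can attain \eqref{eq:bound-multi} with no logarithmic factor. Second, NB calls the oracle outside $X$. A Lipschitz convex function on $X$ always extends to $\R^d$, but an oracle for the extension may be costly, so a variant whose trial points stay in $X$ would be useful. Third, the free energy argument is Euclidean, and we do not know whether it has a counterpart for the $\ell_p$ geometries studied in \cite{AFKT}.

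\appendix

\section{Technical Results}\label{sec:technical}

The three lemmas below are known, and proofs are included for completeness. The first collects properties of entropy (see \cite{CT}).

\begin{lemma}\label{lem:entropy}
Let $Y$ be a regular random vector, and let $Y^+$ be a random vector in the same space with a finite second moment. Let $V\ge0$ be a measurable function of at most quadratic growth with $\int e^{-V}<\infty$.
\begin{itemize}
\item[a)] Suppose that $Y^+=\Psi_\zeta(Y)$, where $\zeta$ is independent of $Y$, each $\Psi_\zeta$ is a bijection which multiplies Lebesgue measure by the same constant $a>0$, and $\Psi_\zeta(y)$ and $\Psi_\zeta^{-1}(y)$ are measurable in $(\zeta,y)$. Then $Y^+$ is regular and $\Ent(Y^+)\ge\Ent(Y)+\log a$.
\item[b)] $\Ent(Y)\le\E[V(Y)]+\log\int e^{-V}$.
\item[c)] Suppose that $Y^+$ is obtained from $Y$ by a Markov kernel which leaves invariant the probability measure with density proportional to $e^{-V}$. Then $Y^+$ is regular and
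\[
\E[V(Y^+)]-\Ent(Y^+)\le\E[V(Y)]-\Ent(Y).
\]
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $q$ be the density of $Y$. Given $\zeta$, the vector $Y^+$ has density $q_\zeta=a^{-1}q\circ\Psi_\zeta^{-1}$, whose entropy is $\Ent(Y)+\log a$. The density of $Y^+$ is $\E[q_\zeta]$, so the inequality follows from the concavity of $t\mapsto-t\log t$ and Fubini's theorem. A finite second moment rules out $\Ent(Y^+)=+\infty$.

b)--c) The quantity $\E[V(Y)]-\Ent(Y)+\log\int e^{-V}$ is the relative entropy of the law of $Y$ with respect to the probability measure in c). It is nonnegative, which gives b). By the data processing inequality, it does not increase when the same kernel is applied to both measures. Hence the relative entropy of $Y^+$ is finite, $Y^+$ is regular, and c) holds.
\end{proof}

The second is the random scaling identity of \cite{ZC}, in a form which allows any choice of subgradients.

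\begin{lemma}\label{lem:exp}
Let $\psi:\R^d\to\R$ be convex, and let $\psi'$ be a measurable selection of $\partial\psi$ of at most linear growth. If $\theta$ is exponential with mean one, then for all $x,v\in\R^d$,
\[
\E[\psi(x+\theta v)]-\psi(x)=\E\inner{\psi'(x+\theta v)}{v}.
\]
\end{lemma}

\begin{proof}
The convex function $q(t):=\psi(x+tv)$ is locally Lipschitz continuous. It has $\inner{\psi'(x+tv)}{v}$ as a subgradient at $t$, so this number equals $q'(t)$ for almost every $t$. By Fubini's theorem,
\[
\E[q(\theta)]-q(0)=\int_0^\infty q'(t)\Pr(\theta>t)\,dt=\int_0^\infty q'(t)e^{-t}\,dt=\E[q'(\theta)].\qedhere
\]
\end{proof}

The third is the generalization bound for regularized empirical minimizers \cite{BE}.

\begin{lemma}\label{lem:stability}
Fix $c,u\in\R^d$ and $\lam>0$. Let $\hat x$ be as in \eqref{eq:psi}, where $Q$ is the uniform distribution on $b$ independent samples $z_1,\ldots,z_b$ from $P$. Then
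\[
\E[\phi(\hat x)]\le\phi(u)+\frac{\|u-c\|^2}{2\lam}+\frac{2\lam M^2}b.
\]
\end{lemma}

\begin{proof}
Let $\psi^{(l)}$ and $\hat x^{(l)}$ be obtained by replacing $z_l$ with an independent copy. The function $\psi-\psi^{(l)}$ is $(2M/b)$-Lipschitz continuous, so strong convexity gives
\[
\frac{\|\hat x^{(l)}-\hat x\|^2}{\lam}\le\psi(\hat x^{(l)})-\psi(\hat x)+\psi^{(l)}(\hat x)-\psi^{(l)}(\hat x^{(l)})\le\frac{2M}b\|\hat x^{(l)}-\hat x\|.
\]
Thus $\|\hat x^{(l)}-\hat x\|\le2\lam M/b$. The vector $\hat x^{(l)}$ has the law of $\hat x$ and is independent of $z_l$. Hence
\[
\E[F(\hat x)]=\frac1b\sum_{l=1}^b\E[f(\hat x^{(l)};z_l)]\le\frac1b\sum_{l=1}^b\E[f(\hat x;z_l)]+\frac{2\lam M^2}b.
\]
It follows that $\E[\phi(\hat x)]-2\lam M^2/b\le\E[\psi(\hat x)]\le\E[\psi(u)]=\phi(u)+\|u-c\|^2/(2\lam)$.
\end{proof}

\end{document}
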